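# Iterated Projection Policies for Lost Sales Inventory Systems: A Polynomial-Time Approximation Scheme under Arbitrarily Correlated Demand

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the periodic review lost sales system with an arbitrary lead time and an arbitrarily dependent demand process that is known only through a simulator. We introduce the iterated projection policy and prove that its expected cost is at most $1+\varepsilon$ times the optimum. Its running time is polynomial. The exponent depends only on $\varepsilon$ and on the ratio of the cost of never selling a unit to the cost of losing a sale, and not on the lead time or the demand process. The result extends to capacitated assembly systems and to serial systems of any size. When stock can be written off, it also extends to undiscounted horizons of any length and to the average cost criterion.

## 1. Introduction

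The lost sales system with a positive lead time is a standard example of the curse of dimensionality. Its optimal order depends on every outstanding order. When demand is correlated over time, it also depends on all information that helps to forecast demand.

Van Jaarsveld and Arts (2021) argue that good policies should use this information through a *projection*, that is, a conditional expectation of what an order will meet on arrival. Their projected inventory level (PIL) policy is asymptotically optimal in two regimes for i.i.d. demand, under distributional conditions, and is nearly optimal in experiments. They point out that theory does not explain the quality of projection policies. We ask whether a policy built from projections can be guaranteed to be *arbitrarily close to optimal*, outside any asymptotic regime and without assumptions on how demands depend on each other.

We show that a bounded number of rounds of projection achieves this. One round, called a *pass*, moves forward in time and weighs the projected holding cost of each unit against the projected cost of doing without it. The next pass starts from a guess that the previous pass has corrected. We call the result the *iterated projection* (IP) policy.

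The number of passes is governed by the accuracy and by one economic parameter. With holding cost $h$, penalty $p$, discount factor $\beta$ and horizon $T$, this parameter is

$$\kappa:=\max\Big\{1,\ \frac hp\sum_{t=1}^T\beta^{t-1}\Big\}.\tag{1}$$

It compares the cost of a unit that is never sold with the cost of a lost sale. For $\beta<1$ it is at most $\max\{1,h/((1-\beta)p)\}$ for every horizon. It stays bounded as the lead time or the penalty grows, and as review periods are made shorter.

Our contributions are as follows.

1. We give a polynomial-time approximation scheme for the lost sales system with bounded $\kappa$, any lead time and any dependence between demands (Theorem 2). The error is purely relative, and the number of simulated paths does not depend on the demand process.
2. We obtain the same guarantee for capacitated assembly systems and for serial systems with lost sales (Theorem 3 and Corollary 1). The number of components or stages does not enter the exponent.
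3. For systems that can write off stock, we remove the need for discounting or a bounded horizon (Theorem 4).

The scheme is not fully polynomial, and its exponent is far too large for practice. We do not obtain a polynomial bound for an unbounded, undiscounted horizon without write-offs.

## 2. Brief Literature Review

The model goes back to Karlin and Scarf (1958). Zipkin (2008) established its discrete convexity. For i.i.d. demand, base-stock policies are asymptotically optimal for large penalties (Huh et al. 2009), and constant orders are for long lead times (Goldberg et al. 2016, Xin and Goldberg 2016). Hu (2026) proves a factor $\sqrt2$ for continuous review with Poisson demand. Tong and Xu (2026) improve asymptotic factors in that model and review other recent guarantees.

Two results are closest to ours. Levi et al. (2008) prove that dual balancing costs at most twice the optimum for independent demands and for certain correlated processes, such as AR(1). Chen et al. (2014) give a pseudo-polynomial approximation scheme when the lead time is fixed. We know of no earlier polynomial-time approximation scheme for lost sales with lead times under unrestricted dependence.

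Recursive simulation is used for optimal stopping by Goldberg and Chen (2018). Cetin et al. (2025) and Zhang and Jaillet (2025) use it to run gradient methods on a scenario tree, and we evaluate our iterates in the same way. The effort of such methods is exponential in the number of iterations. The task is therefore to reach a small *relative* error in a number of iterations that does not grow with the instance.

Our proof also draws on the following ideas:

- the decomposition of inventory into units (Muharremoglu and Tsitsiklis 2008);
- the binary representation of two-variable inequalities (Hochbaum and Naor 1994);
- cost balancing (Bar-Yehuda and Even 1981, Levi et al. 2007);
- boosting a greedy matching by a bounded number of passes (McGregor 2005, Assadi et al. 2021).

## 3. Model

Let $\mathcal F_t$ be the exogenous information available at the end of period $t$. It includes past demands, whether served or not, and may include any other signals. The demand $D_t\in\{0,\dots,\bar d\}$ is $\mathcal F_t$-measurable, and its law is otherwise unrestricted. We write $D[a,b]=\sum_{t=a}^bD_t$, similarly for other sequences, and $S_t=D[1,t]$.

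The order $q_t\ge0$ arrives at the start of period $t$. It is placed $\tau\ge0$ periods earlier, so it is $\mathcal F_{t-\tau-1}$-measurable. Period 1 is the first period in which an order can arrive, and $J_0=0$. End-of-period inventory and lost sales are

$$J_t=(J_{t-1}+q_t-D_t)^+,\qquad L_t=(D_t-J_{t-1}-q_t)^+.$$

For $h,p>0$ and $\beta\in(0,1]$, the cost of a policy $\mathrm A$ is

$$C(\mathrm A)=\mathbb E\sum_{t=1}^T\beta^{t-1}(hJ_t+pL_t).$$

Let $C^*$ be the infimum over all policies.

A *simulator* maps a history and a random seed to a path drawn from the conditional law given that history. Seeds are independent of each other and of the actual path. Expectations include the seeds, and measurability statements are meant for fixed seeds. We count simulator calls and arithmetic operations.

## 4. Iterated projection policies

We first describe the idea informally. Number the units in order of arrival. Cumulative sales can reach $k+D[s+1,u]$ by period $u$ only if unit $k$ has arrived by period $s$.

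Suppose that we guess which units arrive and which sales occur. A guessed sale may need a unit that was not guessed. A pass resolves such a conflict by paying equal amounts towards holding the unit and towards giving up the sale. If the payments are small, the guess has been turned into a policy of nearly the same cost.

If the payments are large, they are informative. Every feasible policy disagrees with the guess on at least one side of each conflict, so the payments point towards the optimal policy. The guess "supply equals demand" is at squared distance $O(\kappa C^*)$ from that policy. Hence payments of order $\varepsilon C^*$ cannot persist for long. The rest of this section makes this argument rigorous.

### 4.1. A master problem

One problem covers all our applications. It has periods $1,\dots,n$ and items $1,\dots,m$ with lead times $\tau_i$. Put $\mathcal G^i_t=\mathcal F_{t-\tau_i-1}$. The data are:

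- deterministic weights $h^i_t>0$, and $c_{tu}\ge0$ for distinct $t,u\in\{0,\dots,n\}$;
- $\mathcal F_u$-measurable offsets $d^i_{su}$, for $1\le s\le u\le n$, and caps $M_u$. They take values in $\mathbb N_0\cup\{\infty\}$, and $d^i_{ss}=0$.

A *plan* $(Q,X)$ consists of nonnegative integrable random variables. The variable $Q^i_t$ is $\mathcal G^i_t$-measurable and nondecreasing in $t$, the variable $X_t$ is $\mathcal F_t$-measurable, and

$$X_u\le M_u,\qquad X_u\le Q^i_s+d^i_{su}\quad\text{for all } i \text{ and } s\le u.\tag{2}$$

One may read $Q$ as cumulative arrivals and $X$ as cumulative sales. With $\Lambda_t=S_t-X_t$ and $\Lambda_0=0$, the cost of a plan is

$$K(Q,X)=\mathbb E\Big[\sum_{i,t}h^i_t(Q^i_t-X_t)+\sum_{t,u}c_{tu}(\Lambda_t-\Lambda_u)^+\Big].$$

We also define

$$w_t=\sum_ih^i_t+\sum_u(c_{tu}+c_{ut}),\qquad W_s=\sum_{t=s}^nw_t,\qquad \rho=\max_{i,s}\frac{W_s}{h^i_s},$$

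and

$$V(Q,X)=\mathbb E\sum_{t=1}^nw_t|\Lambda_t|.$$

**Definition 1.** A *guess* $z=(x,y)$ has coordinates $x^i_{t,k},y_{t,k}\in[0,1]$ for $1\le t\le n$ and $k\ge1$. The coordinate $x^i_{t,k}$ is $\mathcal G^i_t$-measurable and has weight $h^i_t$. The coordinate $y_{t,k}$ is $\mathcal F_t$-measurable, has weight $w_t$, and vanishes for $k>M_t$.

Write $\omega_e$ for the weight of coordinate $e$, and let $\langle z,z'\rangle=\mathbb E\sum_e\omega_ez_ez'_e$. We add the fixed entries $y_{t,k}=1$ for $k\le0$ and $0\le t\le n$, and $y_{0,k}=0$ for $k\ge1$. On each path we join entries by *arcs*:

- from $x^i_{t,k}$ to $y_{t,k}$, with weight $h^i_t$, for $k\ge1$;
- from $y_{u,k+S_u}$ to $y_{t,k+S_t}$, with weight $c_{tu}$, for $k\in\mathbb Z$.

The arcs at coordinate $e$ have total weight $\omega_e$. Writing $c(e,e')$ for the weight of an arc, put

$$\Gamma(z)=\mathbb E\sum_{(e,e')}c(e,e')\,(z_e-z_{e'})^+.$$

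An integer plan has the *indicator guess* $x^i_{t,k}=1\{Q^i_t\ge k\}$, $y_{t,k}=1\{X_t\ge k\}$.

**Lemma 1.** *If a plan and a guess satisfy $Q^i_t=\sum_{k\ge1}x^i_{t,k}$ and $X_t=\sum_{k\ge1}y_{t,k}$, then $K(Q,X)\le\Gamma(z)$. Equality holds for the indicator guess of an integer plan.*

*Proof.* We have $Q^i_t-X_t=\sum_{k\ge1}(x^i_{t,k}-y_{t,k})$ and $\Lambda_t-\Lambda_u=\sum_{k\in\mathbb Z}(y_{u,k+S_u}-y_{t,k+S_t})$. The positive part is subadditive. For an indicator guess, the terms of each sum have the same sign. ∎

### 4.2. A single pass

Fix $\gamma\le1/10$ with $1/\gamma\in\mathbb N$, and put $\eta=\gamma^4$ and $N=\lceil4\rho/\gamma^2\rceil$. The input is a guess $z$ that vanishes for all $k$ above some constant.

Draw $\xi$ uniformly from $[\gamma,1-\gamma]$, and round $z$ to $\hat z$ by

$$\hat x=1\{x\ge\xi\},\qquad \hat y=1\{y\ge\xi+\eta\}.$$

The pass maintains *balances*, which are functions of the path. Initially they are $a=1-\hat x$ and $b=\hat y$.

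The pairs $(i,s)$ are treated in order of their ordering dates $s-\tau_i$, with ties broken by $i$. For the current pair and each $k\ge1$, let

$$H_k=\sum_{t\ge s}h^i_t\,a^i_{t,k},\qquad P_k=\sum_{u\ge s}w_u\,b_{u,\,k+d^i_{su}},$$

where terms with an infinite offset are omitted. These are the unpaid costs of holding unit $k$ and of doing without it. Both lie in $[0,W_s]$, and different $k$ involve different balances. The pair is treated as follows.

1. **Payment.** Repeat the following step $N$ times. Simulate a path given $\mathcal G^i_s$ with a new seed, and let $\hat H_k,\hat P_k$ be the current values of $H_k,P_k$ on that path. For every $k$, multiply the balances occurring in $H_k$ by $1-\hat P_k/W_s$, and those occurring in $P_k$ by $1-\hat H_k/W_s$. These factors apply on all continuations of the current history.
2. **Release.** Simulate $N$ further paths given $\mathcal G^i_s$, and let $\bar H_k$ be the average of $H_k$ over them. Unit $k$ is *released at* $(i,s)$ if $\bar H_k\le\zeta:=\gamma h^i_s/4$. Otherwise the balances occurring in $P_k$ are marked as *blocked*. Marking does not change their values.

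Let $Q^i_t$ be the number of distinct units released at some $(i,s)$ with $s\le t$. Let $X_u$ be the sum of the final balances $b_{u,j}$ that were never blocked.

This is a plan. Measurability holds because the factors and decisions of the pair $(i,s)$ are $\mathcal G^i_s$-measurable. For large $k$ we have $a^i_{s,k}=1$ throughout, so $Q$ is bounded. If $b_{u,j}$ is not blocked, then either $j\le d^i_{su}$ or unit $j-d^i_{su}$ is released at $(i,s)$. Together with $b\le\hat y$, this gives (2).

Let $v$ be the vector whose $x$-coordinates are the total decreases of $a$, and whose $y$-coordinates are minus the total decreases of $b$. The expected total payment is

$$Y=\mathbb E\sum_e\omega_e|v_e|.$$

Since $|v_e|\le1$, we have $\|v\|^2\le Y$. The next lemma shows that $v$ points towards every integer plan.

**Lemma 2.** *If $z^*$ is the indicator guess of an integer plan that does not depend on the seeds, then $\langle v,z^*-z\rangle\ge\eta Y/2$.*

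*Proof.* Fix a pair $(i,s)$, a unit $k$ and one payment step. Condition on $\mathcal G^i_s$, on $\xi$ and on all earlier seeds. Let $H^\circ,P^\circ$ be the conditional means of $H_k,P_k$ before the step.

The step pays $H_k\hat P_k/W_s$ on the $x$-coordinates and $P_k\hat H_k/W_s$ on the $y$-coordinates. The simulated and the actual path are conditionally i.i.d. Both payments therefore have conditional mean

$$\pi=H^\circ P^\circ/W_s.\tag{3}$$

Only positive balances change. Thus $x<\xi$ on each $x$-coordinate that pays, and $y\ge\xi+\eta$ on each $y$-coordinate that pays.

Put $\chi=x^{*i}_{s,k}$, which is $\mathcal G^i_s$-measurable. Monotonicity of the plan and (2) give

$$x^{*i}_{t,k}\ \ge\ \chi\ \ge\ y^*_{u,\,k+d^i_{su}}\qquad(t,u\ge s).$$

The step therefore contributes at least

$$\mathbb E\big[\pi(\chi-\xi)+\pi(\xi+\eta-\chi)\big]=\eta\,\mathbb E\pi$$

to the inner product. It contributes $2\,\mathbb E\pi$ to $Y$. Summing over pairs, units and steps proves the claim. ∎

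The cost of the plan is controlled by the same payments. Sampling creates no additive error.

**Lemma 3.** *The plan produced by a pass satisfies $K(Q,X)\le(1+2\gamma)\big(\Gamma(\hat z)+Y\big)$.*

*Proof.* Let $\tilde x^i_{t,k}$ indicate that unit $k$ is released at some $(i,s)$ with $s\le t$. Let $\tilde y$ be the final balance $b$ with blocked entries set to zero. Lemma 1 gives $K(Q,X)\le\Gamma(\tilde z)$.

Define the *residual* of $(i,s,k)$ as $H_k$ if the unit is released there and as $P_k$ otherwise, both evaluated after the payment phase of $(i,s)$. The function $\Gamma$ is nondecreasing in $x$, and changing coordinate $e$ by an amount $\Delta$ changes the sum over arcs by at most $\omega_e|\Delta|$. Every increase from $\hat x$ to $\tilde x$ is covered by a payment or a residual. The same holds for every decrease from $\hat y$ to $\tilde y$, and $\tilde y\le\hat y$. Hence

$$\Gamma(\tilde z)\le\Gamma(\hat z)+Y+\mathbb E[\text{sum of residuals}].\tag{4}$$

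Fix $(i,s,k)$. Condition on $\mathcal G^i_s$, on $\xi$ and on the seeds up to the end of this payment phase. Let $H^\circ,P^\circ$ now denote the conditional means at that moment. The conditional mean of the residual is

$$H^\circ\,\mathbb P(\bar H_k\le\zeta)+P^\circ\,\mathbb P(\bar H_k>\zeta).$$

By Markov's inequality, the second term is at most $H^\circ P^\circ/\zeta$. For the first term we distinguish three cases.

1. If $h^i_sa^i_{s,k}>\zeta$, the term is zero, because $a^i_{s,k}$ takes the same value on all simulated paths.
2. If $P^\circ\ge\zeta$, the term is at most $H^\circ P^\circ/\zeta$.
3. Otherwise $a^i_{s,k}\le1/4$. Since $d^i_{ss}=0$ and $w_s\ge h^i_s$, the conditional mean of $b_{s,k}$ is also at most $1/4$. So $O^i_{s,k}:=(1-a^i_{s,k}-b_{s,k})^+$ has conditional mean at least $1/2$.

   The term is at most $2\zeta$. This is clear if $H^\circ\le2\zeta$. If $H^\circ>2\zeta$, then $\operatorname{Var}\bar H_k\le W_sH^\circ/N$, and Chebyshev's inequality bounds the term by $4W_s/N\le2\zeta$. The term is therefore at most the conditional mean of $\gamma h^i_sO^i_{s,k}$.

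In all cases, the expected residual is at most

$$\frac2\zeta\,\mathbb E[H^\circ P^\circ]+\gamma h^i_s\,\mathbb E\,O^i_{s,k}.\tag{5}$$

Balances only decrease. By (3), the expected payment made for $(i,s,k)$ is thus at least $2N\,\mathbb E[H^\circ P^\circ]/W_s$. Since $W_s/(N\zeta)\le\gamma$, the first terms in (5) sum to at most $\gamma Y$.

Next, $O^i_{s,k}$ is at most $(\hat x^i_{s,k}-\hat y_{s,k})^+$ plus the values of $|v|$ at these two coordinates. As $\sum_ih^i_s\le w_s$, the second terms in (5) sum to at most $\gamma(\Gamma(\hat z)+Y)$. Substituting in (4) completes the proof. ∎

### 4.3. Convergence in a bounded number of passes

We smooth $\Gamma$. Let $\phi(r)$ equal $0$ for $r\le0$, $r^2/(2\eta)$ for $0\le r\le\eta$, and $r-\eta/2$ for $r\ge\eta$. This function is convex and satisfies

$$r^+-\eta/2\le\phi(r)\le r^+,\qquad \phi'(r)^2\le2\phi(r)/\eta.$$

Define $\Phi$ as $\Gamma$ with $\phi$ in place of the positive part.

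Let $g_e$ be the derivative of $\sum c(e',e'')\phi(z_{e'}-z_{e''})$ with respect to $z_e$ on a given path, divided by $\omega_e$. Let $\hat g_e$ be the value of $g_e$ on a path simulated with a new seed. The simulation is conditional on $\mathcal G^i_t$ for $x^i_{t,k}$ and on $\mathcal F_t$ for $y_{t,k}$, and one path serves all $k$. The following lemma is proved in Appendix A.

**Lemma 4.** *Let $z^*$ be as in Lemma 2, and put $K^*=\Gamma(z^*)$. Then*

$$\langle\hat g,z-z^*\rangle\ge\Phi(z)-K^*,\qquad\|\hat g\|^2\le4\Phi(z)/\eta,\tag{6}$$

$$(1-2\gamma)\,\Gamma(\hat z)\le\Phi(z)+\tfrac32\eta K^*+6\eta\gamma^{-2}\|z-z^*\|^2.\tag{7}$$

**Definition 2.** Put $\alpha=\gamma\eta^2/4$ and $R=1/(\alpha\gamma)=4\gamma^{-10}$. The first guess $z^1$ is

$$x^i_{t,k}=1\{k\le\tilde S^i_t\},\qquad y_{t,k}=1\{k\le\min(S_t,M_t)\},$$

where $\tilde S^i_t$ is the value of $S_t$ on a path simulated given $\mathcal G^i_t$. For $r=1,\dots,R$, run a pass on $z^r$ and set

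$$z^{r+1}=\Pi\big(z^r-\alpha\hat g^r+(2\alpha/\eta)\,v^r\big).$$

Here $\Pi$ truncates each coordinate to $[0,1]$ and sets $y_{t,k}=0$ for $k>M_t$. The *IP plan* is the plan produced by pass $r$, where $r$ is drawn uniformly from $\{1,\dots,R\}$.

Each update preserves measurability. By induction, $z^r$ vanishes for $k>rn\bar d$, so it is a valid input to a pass.

**Theorem 1.** *For every plan $(Q^*,X^*)$, the expected cost of the IP plan is at most*

$$K(Q^*,X^*)+41\gamma\,\big(K(Q^*,X^*)+2V(Q^*,X^*)\big).$$

*Proof.* We may assume that the plan is integer. Indeed, add one uniform $[0,1)$ variable to all its entries and round down. This preserves (2), and it preserves $K$ and $V$ on average.

Let $z^*$ be the indicator guess of the plan. Write $K^*$ and $V^*$ for its values of $K$ and $V$, and put $\bar K=K^*+2V^*$ and $\Delta_r=\|z^r-z^*\|^2$.

Because $Q^{*i}_t$ is $\mathcal G^i_t$-measurable,

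$$\mathbb E|\tilde S^i_t-Q^{*i}_t|=\mathbb E|S_t-Q^{*i}_t|\le\mathbb E(Q^{*i}_t-X^*_t)+\mathbb E|\Lambda^*_t|.$$

Also $|\min(S_t,M_t)-X^*_t|\le|\Lambda^*_t|$. The $x$-coordinates therefore contribute at most $K^*+V^*$ to $\Delta_1$, and the $y$-coordinates at most $V^*$. Thus $\Delta_1\le\bar K$.

Let $F_r=\Phi(z^r)+Y_r$ and $\psi^r=\hat g^r-(2/\eta)v^r$. Lemma 2 and (6) give

$$\langle\psi^r,z^r-z^*\rangle\ge F_r-K^*,\qquad\|\psi^r\|^2\le2\|\hat g^r\|^2+8\eta^{-2}\|v^r\|^2\le8F_r/\eta^2.$$

Truncation does not increase the distance to $z^*$, so

$$\Delta_{r+1}\le\Delta_r-2\alpha\big((1-\gamma)F_r-K^*\big).$$

Summing this inequality and using $\alpha R=1/\gamma$ yields

$$\Delta_r\le\frac{3\bar K}\gamma\quad(r\le R),\qquad\frac1R\sum_{r=1}^RF_r\le\frac{K^*+\gamma\bar K/2}{1-\gamma}.$$

With $\eta=\gamma^4$, the first bound and (7) give $(1-2\gamma)\Gamma(\hat z^r)\le\Phi(z^r)+19\gamma\bar K$. By Lemma 3 and the second bound, the IP plan costs at most

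$$\frac{1+2\gamma}{(1-2\gamma)(1-\gamma)}\,(K^*+20\gamma\bar K)\le(1+7\gamma)(K^*+20\gamma\bar K)\le K^*+41\gamma\bar K.\qquad∎$$

## 5. Approximation schemes

We now apply Theorem 1 to inventory systems. In each case we show that $V$ is at most a bounded multiple of the cost. The running times follow from Lemma 7 in Section 6. Throughout, $0<\varepsilon<1$.

### 5.1. The canonical system and multi-echelon systems

**Theorem 2.** *For the system of Section 3, with any lead time and any demand process, there is an IP policy with*

$$C(\mathrm{IP})\le(1+\varepsilon)\,C^*.$$

*It uses $(2+T+p/h)^{O((\kappa/\varepsilon)^{11})}$ simulator calls. The number of arithmetic operations obeys the same bound multiplied by $\bar d$.*

We prove this for a more general *assembly system*. A sale requires one unit of each of $m$ components. Component $i$ has lead time $\tau_i$, holding cost $h_i>0$ and capacities $q^i_t\le\bar q^i_t\in\mathbb N_0\cup\{\infty\}$. All components start empty and can arrive from period 1. Define $\kappa$ by (1) with $h=\sum_ih_i$.

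**Theorem 3.** *The assembly system has an IP policy with $C(\mathrm{IP})\le(1+\varepsilon)C^*$. The bounds of Theorem 2 hold with base $2+mT+p/\min_ih_i$.*

*Proof of Theorems 2 and 3.* Take $n=T$ and $h^i_t=\beta^{t-1}h_i$. Let $p_t=\beta^{t-1}p$ for $t\le T$, and $p_{T+1}=0$. Put $c_{t0}=p_t-p_{t+1}$, and let all other $c_{tu}$ vanish. For $0\le s\le u$ let

$$d^i_{su}=\min_{s\le t\le u}\big(\bar q^i[s+1,t]+D[t+1,u]\big),\qquad M_u=\min_id^i_{0u}.$$

Consider any policy of finite cost $C$. By conditioning on its randomization we may take it to be deterministic. Let $Q$ and $X$ be its cumulative arrivals and sales, with $Q^i_0=X_0=0$. For $s\le t\le u$,

$$X_u\le Q^i_t+D[t+1,u]\le Q^i_s+\bar q^i[s+1,t]+D[t+1,u],$$

so $(Q,X)$ is a plan. Here $\Lambda_t=L[1,t]$, and summation by parts gives $K(Q,X)=C$. Moreover,

$$V(Q,X)=\mathbb E\sum_sW_sL_s\le(\kappa+1)\,\mathbb E\sum_sp_sL_s\le(\kappa+1)\,C.$$

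Thus $K+2V\le5\kappa C$.

Conversely, take any plan $(Q,X)$. Order so that cumulative arrivals are

$$\tilde Q^i_t=\min\{Q^i_t,\ \tilde Q^i_{t-1}+\bar q^i_t\},\qquad\tilde Q^i_0=0,$$

and sell whenever possible. This policy is feasible. Unrolling the recursions shows that its cumulative sales are

$$\tilde X_u=\min_i\min_{0\le t\le u}\big(\tilde Q^i_t+D[t+1,u]\big)=\min_i\min_{0\le s\le u}\big(Q^i_s+d^i_{su}\big)\ge X_u.$$

As $\tilde Q\le Q$, its cost is at most $K(Q,X)$.

Apply this construction to the IP plan with $1/\gamma=\lceil205\kappa/\varepsilon\rceil$. Theorem 1 gives the cost bound. Finally, $\rho\le(\kappa+1)p/\min_ih_i$, so Lemma 7 gives the running time. ∎

A serial system reduces to an assembly system, in the spirit of Rosling (1989). Let stage 1 face the customers, and let $\tau_i$ be the sum of the lead times into stages $1,\dots,i$. Let $Q^i_t$ be the total shipped towards stage $i$ by period $t-\tau_i$. Echelon holding costs $h_i>0$ are charged on $Q^i_t-X_t$.

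**Corollary 1.** *Theorem 3 also holds for the uncapacitated serial system with lost sales.*

*Proof.* This is the assembly system with the extra constraints $Q^1_t\le\dots\le Q^m_t$. Replacing $Q^i_t$ by $\min_{j\ge i}Q^j_t$ enforces them. It preserves measurability and sales, and it increases no cost. ∎

### 5.2. Long horizons with write-offs

We return to one item without capacities, and set $\beta=1$. After demand in period $t$, the decision maker may now write off an amount $o_t$ of the remaining stock at a cost $\theta>0$ per unit. The period cost is $hJ_t+pL_t+\theta o_t$, where $J_t$ is the stock that is kept. The optimal policy has the same option. Put

$$\kappa'=\frac{h+p+\theta}{\min\{p,\theta\}},\qquad\delta=\frac\varepsilon5,\qquad n_0=\Big\lceil\frac{p+\theta}{\delta h}\Big\rceil,\qquad\ell=1+\Big\lfloor\frac{\delta\theta}h\Big\rfloor.$$

Following the shifting idea of Baker (1994), we cut time into *blocks* of $n_0$ periods with a uniformly random offset. The first and last blocks may be shorter. Our policy writes off all stock at the end of each block except the last. We cut each block further into *segments* of $\ell$ periods, of which the final one may be shorter.

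Each block gives a master problem with $m=1$. Number its periods $1,\dots,n$, and let $f(u)$ be the first period of the segment containing $u$. The data are as follows.

- $M_u=\infty$.
- $d_{su}=D[s+1,u]$ if $s\ge f(u)$, and $d_{su}=\infty$ otherwise.
- $h_u=h$, except that $h_n=h+\theta$ in blocks other than the last.

Let $t_0=0$, and let $t_1<t_2<\cdots$ list the first and last periods of the segments. With $\Psi(r)=pr^++\theta(-r)^+$, choose the weights $c_{tu}$ so that the second sum in $K$ equals

$$\sum_j\Psi(\Lambda_{t_j}-\Lambda_{t_{j-1}})+\sum_uh_u(\Lambda_{f(u)}-\Lambda_u)^+.\tag{8}$$

The next two lemmas are proved in Appendix B.

**Lemma 5.** *Every plan for a block yields a policy that starts the block empty and costs at most $K(Q,X)$ in that block, including any final write-off.*

**Lemma 6.** *Every deterministic policy of finite cost $C$ yields plans for the blocks whose total cost, averaged over the offset, is at most $(1+2\delta)C$. Each of these plans satisfies $V\le O(\kappa'^2/\delta^2)\,K$.*

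**Theorem 4.** *For the system with write-offs, with any horizon, lead time and demand process, there is an IP policy with $C(\mathrm{IP})\le(1+\varepsilon)C^*$. It uses*

$$T\,(2+p/h)^{\mathrm{poly}(\kappa'/\varepsilon)}$$

*simulator calls. The number of arithmetic operations obeys the same bound multiplied by $\bar d$. The factor $1+\varepsilon$ also holds for the long-run average cost, with the same effort per period.*

*Proof.* Choose $\gamma$ of order $\delta^3/\kappa'^2$, small enough that $41\gamma(K+2V)\le\delta K$ for the plans of Lemma 6. Apply Lemma 5 to the IP plan of each block. By Theorem 1 and Lemma 6, the expected total cost is at most

$$(1+\delta)(1+2\delta)\,C^*\le(1+\varepsilon)\,C^*.$$

Both $n_0$ and $\rho\le W_1/h$ are at most $\mathrm{poly}(\kappa'/\varepsilon)(1+p/h)$; see (9) in Appendix B. Lemma 7 then gives the running time.

On an infinite horizon there is no last block. The same argument bounds our expected cost in the first $T$ periods by $1+\varepsilon$ times the expected cost of any policy in the first $T+n_0$ periods. Divide by $T$ and take the limit superior. ∎

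## 6. Computational aspects

A guess is a function on a scenario tree that may be exponentially large or infinite. The policy never stores it and evaluates it only on the paths that it needs.

**Lemma 7.** *The IP plan can be implemented online with $(2+mn\rho)^{O(\gamma^{-11})}$ simulator calls. The number of arithmetic operations obeys the same bound multiplied by $\bar d$.*

*Proof.* Fix one seed for each simulation prescribed in Section 4. To evaluate pass $r$ and $z^{r+1}$ on a path, we need $z^r$ on that path, on $2N$ simulated paths for each pair $(i,s)$, and on $(m+1)n$ simulated paths for $\hat g^r$.

A path simulated for $(i,s)$ shares its history in $\mathcal G^i_s$ with the given path. The factors of all earlier payment steps are therefore the same on both paths and are already known. In particular, a pass never calls itself.

The recursion thus has depth $R=4\gamma^{-10}$ and branching $O(mnN)$, where $N=O(\rho/\gamma^2)$. Only units $k\le(R+1)n\bar d$ occur, so the work per path is $\mathrm{poly}(m,n,N,R)\,\bar d$. Each decision depends only on the history observed when it is made. ∎

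The seeds can be drawn once in advance. By Markov's inequality, the resulting deterministic policy for a finite horizon costs at most $(1+2\varepsilon)C^*$ with probability at least $1/2$.

The arithmetic is linear in $\bar d$, and hence pseudo-polynomial if demands are encoded in binary. Large or real-valued demands can be rounded. In the system of Section 3, scale demands to $[0,1]$ and round them down to multiples of $1/\bar d$. This changes the cost of any order sequence by at most $T(hT+p)/\bar d$.

## 7. Conclusion

A bounded number of projection passes comes within any fixed percentage of the optimal lost sales policy. For bounded $\kappa$, neither a long pipeline nor a complicated demand process prevents near-optimal control in polynomial time. The same holds for assembly and serial systems.

Two questions remain open for correlated demand. The first is whether $\kappa$ can be removed from the exponent without write-offs. The second is whether the running time can be made polynomial in $1/\varepsilon$.

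## References

Assadi S, Liu SC, Tarjan RE (2021) An auction algorithm for bipartite matching in streaming and massively parallel computation models. *Symposium on Simplicity in Algorithms*.

Baker BS (1994) Approximation algorithms for NP-complete problems on planar graphs. *J. ACM* 41(1).

Bar-Yehuda R, Even S (1981) A linear-time approximation algorithm for the weighted vertex cover problem. *J. Algorithms* 2(2).

Cetin S, Chen Y, Goldberg DA (2025) Online stochastic packing and combinatorial allocation with general correlations. arXiv:2508.13458.

Chen W, Dawande M, Janakiraman G (2014) Fixed-dimensional stochastic dynamic programs: An approximation scheme and an inventory application. *Oper. Res.* 62(1).

Goldberg DA, Chen Y (2018) Beating the curse of dimensionality in options pricing and optimal stopping. arXiv:1807.02227.

Goldberg DA, Katz-Rogozhnikov DA, Lu Y, Sharma M, Squillante MS (2016) Asymptotic optimality of constant-order policies for lost sales inventory models with large lead times. *Math. Oper. Res.* 41(3).

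Hochbaum DS, Naor J (1994) Simple and fast algorithms for linear and integer programs with two variables per inequality. *SIAM J. Comput.* 23(6).

Hu M (2026) A tight $\sqrt2$ guarantee for base stock and a 1.6 guarantee for $(r,Q)$ policies in continuous-review lost-sales inventory systems. arXiv:2610.34576.

Huh WT, Janakiraman G, Muckstadt JA, Rusmevichientong P (2009) Asymptotic optimality of order-up-to policies in lost sales inventory systems. *Management Sci.* 55(3).

Karlin S, Scarf H (1958) Inventory models of the Arrow-Harris-Marschak type with time lag. In *Studies in the Mathematical Theory of Inventory and Production*. Stanford University Press.

Levi R, Janakiraman G, Nagarajan M (2008) A 2-approximation algorithm for stochastic inventory control models with lost sales. *Math. Oper. Res.* 33(2).

Levi R, Pál M, Roundy RO, Shmoys DB (2007) Approximation algorithms for stochastic inventory control models. *Math. Oper. Res.* 32(2).

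McGregor A (2005) Finding graph matchings in data streams. *APPROX-RANDOM*.

Muharremoglu A, Tsitsiklis JN (2008) A single-unit decomposition approach to multiechelon inventory systems. *Oper. Res.* 56(5).

Rosling K (1989) Optimal inventory policies for assembly systems under random demands. *Oper. Res.* 37(4).

Tong W, Xu Y (2026) Improved asymptotic approximation guarantees for continuous-review lost-sales and dual-sourcing inventory models. arXiv:2611.24889.

van Jaarsveld W, Arts J (2021) Projected inventory level policies for lost sales inventory systems: Asymptotic optimality in two regimes. arXiv preprint.

Xin L, Goldberg DA (2016) Optimality gap of constant-order policies decays exponentially in the lead time for lost sales models. *Oper. Res.* 64(6).

Zhang J, Jaillet P (2025) Efficient online mirror descent stochastic approximation for multi-stage stochastic programming. arXiv:2506.15392.

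Zipkin P (2008) On the structure of lost-sales inventory models. *Oper. Res.* 56(4).

## Appendix A. Proof of Lemma 4

Convexity on each path gives $\langle g,z-z^*\rangle\ge\Phi(z)-\Phi(z^*)\ge\Phi(z)-K^*$.

The arcs at $e$ have total weight $\omega_e$. By the Cauchy–Schwarz inequality, $\omega_eg_e^2$ is at most the sum of $c\,(\phi')^2$ over these arcs. Each arc has two ends and $(\phi')^2\le2\phi/\eta$, so $\|g\|^2\le4\Phi(z)/\eta$.

Condition on the earlier seeds and on the information with respect to which $z_e$ is measurable. Then $z_e-z^*_e$ is fixed, and $\hat g_e$ has the same law as $g_e$. Both bounds therefore carry over to $\hat g$, which proves (6).

For (7), fix the path, the guess and an arc $(e,e')$. The event $\{\hat z_e=1,\ \hat z_{e'}=0\}$ requires $z_{e'}-\eta<\xi\le z_e$. Its probability is at most

$$\frac{(z_e-z_{e'}+\eta)^+}{1-2\gamma}\le\frac{\phi(z_e-z_{e'})+3\eta/2}{1-2\gamma}.$$

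The probability is zero unless $z_e\ge\gamma$ and $z_{e'}\le1-\gamma/2$. In that case

$$1\le(z^*_e-z^*_{e'})^++4\gamma^{-2}\big[(z_e-z^*_e)^2+(z_{e'}-z^*_{e'})^2\big],$$

because either $(z^*_e,z^*_{e'})=(1,0)$, or $z^*_e=0$, or $z^*_{e'}=1$. We may therefore multiply the term $3\eta/2$ by this right-hand side. Summing over arcs with their weights gives (7), since $z$ and $z^*$ agree on the fixed entries. ∎

## Appendix B. Proofs of Lemmas 5 and 6

*Proof of Lemma 5.* Let $\Lambda'_0=0$, and with $f=f(u)$ define

$$\Lambda'_u=\max\Big\{\Lambda_f,\ \max_{f\le s\le u}(S_s-Q_s)\Big\},\qquad J'_u=Q_u-S_u+\Lambda'_u.$$

Constraint (2) says that $\Lambda_u\ge S_s-Q_s$ for $f\le s\le u$. Hence $\Lambda'_f=\Lambda_f$, the process $\Lambda'$ is nondecreasing within segments, and $\Lambda'_u$ lies between $\Lambda_f$ and $\Lambda_u$. It follows that

$$0\le J'_u\le Q_u-X_u+(\Lambda_f-\Lambda_u)^+.$$

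The function $\Psi$ is subadditive, and it is additive on increments of equal sign. Since $\Lambda'$ at the end of a segment lies between the values of $\Lambda$ at its two ends,

$$\sum_u\Psi(\Lambda'_u-\Lambda'_{u-1})\le\sum_j\Psi(\Lambda_{t_j}-\Lambda_{t_{j-1}}).$$

Now order $q_u=Q_u-Q_{u-1}$, with $Q_0=0$, and write off any stock above $J'_u$. Let $E_u=J'_u-J_u\ge0$, with $E_0=0$. Then

$$E_u-E_{u-1}=\Lambda'_u-\Lambda'_{u-1}-L_u+o_u.$$

If $o_u>0$, then $E_u=L_u=0$. So $o_u\le(\Lambda'_{u-1}-\Lambda'_u)^+$ in every period. Summing the identity then gives

$$L[1,n]\le\Lambda'_n+o[1,n]\le\sum_u(\Lambda'_u-\Lambda'_{u-1})^+.$$

Penalties and write-offs therefore cost at most the first sum in (8). Holding and any final write-off cost at most $\sum_uh_uJ'_u$, which the remaining terms of $K$ cover. ∎

*Proof of Lemma 6.* Let the given policy remove stock first in, first out. For each block, consider only the units that arrive in that block, and let $Q$ be their cumulative number. Their inventory and write-offs are at most those of the policy. The demand in the block that they do not serve exceeds the policy's lost sales by at most its inventory at the start of the block.

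Postpone each write-off of these units to the earliest period, at or after its own, that starts a segment. If the block contains no such period, keep the unit to the end of the block. Each postponement adds at most $h(\ell-1)\le\delta\theta$ per unit. A unit kept to the end pays at most $\theta$ through $h_n$, in place of its original write-off.

Let $X$ be the cumulative sales and postponed write-offs of these units. Then $X\le Q$, and within a segment $X_u-X_s\le D[s+1,u]$. Thus $(Q,X)$ is a plan, and $\Lambda$ is nondecreasing within segments. The second sum in (8) vanishes. By subadditivity of $\Psi$,

$$K(Q,X)\le(1+\delta)\,C_{\rm block}+p\,\mathbb EJ_{\rm start}+\theta\,\mathbb EJ_{\rm end}.$$

The quantities on the right refer to the given policy, and the final term is absent in the last block.

Each period ends a block other than the last with probability at most $1/n_0$. On average over the offset, the boundary terms therefore sum to at most

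$$\frac{p+\theta}{n_0}\sum_t\mathbb EJ_t\le\delta C.$$

This proves the first claim.

Monotonicity within segments gives $\max_u|\Lambda_u|\le\sum_j|\Lambda_{t_j}-\Lambda_{t_{j-1}}|$. Hence $V\le W_1K/\min\{p,\theta\}$. There are at most $2\lceil n_0/\ell\rceil$ terms in the first sum of (8), so

$$W_1\le3(hn_0+\theta)+4(p+\theta)\lceil n_0/\ell\rceil=O(\kappa'^2/\delta^2)\,\min\{p,\theta\}.\tag{9}$$

This proves the second claim. ∎
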